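# Automorphy of GL(m) ⊗ GL(n) in the regular polarized case

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let π and σ be regular algebraic, cuspidal, polarizable automorphic representations of GL(m) and GL(n) over a totally real or CM field. We prove that the tensor product of their Galois representations is automorphic whenever it is regular and irreducible. There is no restriction on the ranks, the levels or the local components. The main new ingredient is a connectedness theorem for Hecke algebras with fixed local types.

## 1. Introduction

Let $F$ be a totally real or CM field. We write RACP for "regular algebraic, cuspidal and polarizable" in the sense of [BLGGT, §2.1]. For an RACP representation $\pi$ and an isomorphism $\iota:\overline{\mathbf Q}_\ell\cong\mathbf C$, let $r_\iota(\pi)$ be the associated representation of $G_F$. A Galois representation is *automorphic* if it has this form. It is *regular* if its Hodge–Tate weights at each embedding are distinct.

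**Previous results.** Ramakrishnan [R] constructed the functorial product for $\mathrm{GL}_2\times\mathrm{GL}_2$, and Kim–Shahidi [KS] for $\mathrm{GL}_2\times\mathrm{GL}_3$. Neither needs algebraicity or regularity. In unbounded rank, apart from consequences of cyclic automorphic induction, the best results I know are these.

* Dieulefait [D] treats regular tensor products of level one modular forms.
* Arias-de-Reyna, Dieulefait and Pérez [ADP] treat $\mathrm{GL}_2\times\mathrm{GL}_n$ over $\mathbf Q$. The first factor has level one, the second is RACP of level prime to 3, and the product system is regular and irreducible at a density one set of primes.
* Newton and Thorne [NT] treat certain products $\pi\otimes\mathrm{Sym}^{n-1}\pi'$ of Hilbert modular forms, under congruence and local conditions.

We prove the following.

**Theorem A.** *Let $F$ be totally real or CM, and let $\pi,\sigma$ be RACP representations of $\mathrm{GL}_m(\mathbf A_F)$ and $\mathrm{GL}_n(\mathbf A_F)$. Suppose that $r_\iota(\pi)\otimes r_\iota(\sigma)$ is regular and irreducible for one $\ell$ and one $\iota$. Then there is an RACP representation $\Pi$ of $\mathrm{GL}_{mn}(\mathbf A_F)$ such that*
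$$r_\iota(\Pi)\cong r_\iota(\pi)\otimes r_\iota(\sigma)\quad\text{for all }\ell\text{ and }\iota .$$
*In particular $\mathrm{rec}(\Pi_v)\cong\mathrm{rec}(\pi_v)\otimes\mathrm{rec}(\sigma_v)\otimes|\cdot|^{(m-1)(n-1)/2}$ at every finite place $v$.*

By [PT, Theorem 1.7], the hypothesis is also necessary for such a $\Pi$ to exist. Irreducibility is often automatic.

**Corollary B.** *Suppose only that the tensor product is regular. The conclusion of Theorem A holds if some finite component of $\pi$ is a twist of the Steinberg representation. It also holds if $F$ is totally real, $m=2$ and $\pi$ is not CM. In particular, every regular tensor product of finitely many regular algebraic non-CM Hilbert cusp forms over $F$ is automorphic.*

**Method.** As in [ADP], we join $\pi$ by congruences to a representation induced from a character. The chain in [ADP] is explicit and special to $\mathrm{GL}_2/\mathbf Q$. Ours comes from the connectedness of a Hecke algebra (§3). Mazur proved such a statement for $J_0(p)$ [M, II.10.6], and Dieulefait–Pacetti [DP] proposed connectedness as a route to functoriality. Our proof is a positivity argument, in the spirit of the Eichler–Kneser theorem on orthogonal decompositions of lattices.

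We cannot control the primes that occur in the chain. So §§4–7 arrange that automorphy passes through a congruence modulo *every* prime, including 2 and the primes in the level.

## 2. Conventions and quoted results

The cyclotomic character $\epsilon$ has Hodge–Tate weight $-1$. *Weight 0* in rank $d$ means Hodge–Tate weights $\{0,\dots,d-1\}$ at every embedding. From now on *Steinberg* means an unramified twist of the Steinberg representation, or a local Galois representation with the corresponding parameter.

For $F$ imaginary CM, *CSD* means RACP with $\pi^c\cong\pi^\vee$. A place is *split* if it splits in $F/F^+$. A condition imposed at a split place $w$ of $F$ is imposed dually at $w^c$.

PD means potentially diagonalizable. Fontaine–Laffaille representations and sums of crystalline characters are PD, and PD is stable under restriction and tensor product [BLGGT, §1.4].

Write $\mathsf T(\pi,\sigma)$ for the assertion that $r_\iota(\pi)\otimes r_\iota(\sigma)$ is automorphic. It does not depend on $\ell$ or $\iota$.

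**(F1)** The $r_\iota(\pi)$ form a totally odd polarized compatible system. They are pure and satisfy local–global compatibility at all finite places [BLGGT, Theorem 2.1.1], [Ca]. Automorphy is preserved by algebraic twists and by conjugation of coefficients [Cl]. For irreducible regular polarized representations, it is preserved in both directions by soluble CM base change and cyclic CM induction, provided that irreducibility and regularity are retained [AC], [BLGGT, §2.2]. Soluble totally real extensions exist with finitely many prescribed finite completions, linearly disjoint from any given number field [BLGGT, Lemma A.2.1]. Over an imaginary CM field every RACP representation has a CSD twist [CHT, Lemma 4.1.4].

**(F2)** [BLGGT, Proposition 5.3.2]. In a regular compatible system, for a density one set of $\ell$, every irreducible $\ell$-adic member has reduction irreducible on $G_{F(\zeta_\ell)}$.

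**(F3)** [BLGGT, Theorem 4.2.1]. Let $F$ be imaginary CM with $\zeta_\ell\notin F$. Let $\rho_1,\rho_2$ be regular algebraic polarized representations of dimension $N$, PD above $\ell$, with the same reduction and multiplier. If $\ell\ge2(N+1)$ and $\bar\rho_1|_{G_{F(\zeta_\ell)}}$ is irreducible, then $\rho_1$ is automorphic if and only if $\rho_2$ is.

**(F4)** [BLGGT, Theorem 4.4.1]. Let $\pi$ be CSD of rank $d$, with $r=r_\iota(\pi)$ PD above $\ell$. Assume that $\ell>2(d+1)$, that $\zeta_\ell\notin F$, and that $\bar r|_{G_{F(\zeta_\ell)}}$ is irreducible. Let $S$ be a finite set of split places containing all places above $\ell$ and all ramified places of $\pi$. Prescribe lifts $\rho_w$ of $\bar r|_{G_{F_w}}$ for $w\in S$, regular and PD if $w\mid\ell$. Then $\bar r$ has a lift coming from a CSD representation, unramified outside $S$, which lies on the same local component as each $\rho_w$.

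In our applications $\rho_w$ is crystalline for $w\mid\ell$ and has generic parameter for $w\nmid\ell$. The new lift then has the prescribed weights, inertial types and monodromy operators [BLGGT, §§1.3–1.4].

**(F5)** (Tame inertia weights; Breuil, Caruso, Liu; see [CS].) Let $K/\mathbf Q_\ell$ have ramification index $e$. Let $\rho$ be semistable with weights in $[-h,h]$, where $2eh<\ell-1$. Then each character of $I_K$ in $\bar\rho^{\rm ss}$ is a product of the fundamental characters of its level, with exponents of absolute value at most $eh$.

**(F6)** [LLHLM, Theorem 7.3.2, with unramified coefficients]. For each $m$ there are an integer $M_0$ and a nonzero $P\in\mathbf Z[X_1,\dots,X_m]$, independent of the prime $q$, with the following property. Let $\tau=\bigoplus\tilde\epsilon^{\mu_i}$ be an inertial type for $\mathbf Q_q$, where $\tilde\epsilon$ is the Teichmüller lift of $\bar\epsilon$. Suppose that
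$$M_0<\mu_i-\mu_j<q-M_0\ \ (i<j),\qquad P(\mu)\not\equiv0\pmod q .$$
We call such a type *$P$-generic*. Then for any semisimple $\bar\rho:G_{\mathbf Q_q}\to\mathrm{GL}_m(k)$, with $k$ a sufficiently large finite field of characteristic $q$, the potentially crystalline lifting ring over $W(k)$ of weight 0 and type $\tau$ is zero or a domain. (Differences of normalization change $P$ only by an affine substitution.)

**(F7)** [LP, Theorem 0.5]. For each $d\geq 2$ there is a representation $V_d$ of $\mathrm{PGL}_d$ over $\mathbf Z$ with the following property. Let $\Gamma\subset\mathrm{PGL}_d(\overline{\mathbf F}_\ell)$ be finite, and suppose that every $\Gamma$-stable subspace of $V_d\otimes\overline{\mathbf F}_\ell$ is $\mathrm{PGL}_d$-stable. Then, up to conjugacy and for some power $a$ of $\ell$, $\Gamma$ lies between $\mathrm{PSL}_d(a)$ and $\mathrm{PGL}_d(a)$, or between $\mathrm{PSU}_d(a)$ and $\mathrm{PGU}_d(a)$.

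**Replacements.** Let $\pi,\sigma$ be CSD with regular tensor product. Call $\ell$ *suitable* if

* $\ell>2(mn+1)$, and $F,\pi,\sigma$ are unramified above $\ell$;
* both Galois representations are in the Fontaine–Laffaille range;
* the residual tensor product is irreducible on $G_{F(\zeta_\ell)}$ for every $\iota$.

For such an $\ell$ we may make a soluble CM base change that is linearly disjoint from the field cut out by $\bar\epsilon$ and the two residual representations. We may then replace either factor by a lift given by (F4). If the new tensor product is regular, (F1) and (F3) show that the truth of $\mathsf T$ is unchanged. We call this a *replacement*.

We record when Steinberg lifts exist. Suppose that $\ell>d$, that the residue cardinality $q_w$ is $1$ modulo $\ell$, that $\bar r(I_w)$ is unipotent, and that $\bar r$ kills a Frobenius lift. Then $\bar r|_{G_{F_w}}$ has a Steinberg lift. Indeed, put the logarithm of a tame generator in Jordan form, and lift it to a matrix $N$ supported on the superdiagonal with no zero entry there. Send the generator to $\exp N$ and arithmetic Frobenius to $\mathrm{diag}(q_w^{d-1},\dots,1)$.

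**Lemma 2.1.** *Let $r,s$ be algebraic $\ell$-adic representations of $G_F$. If $r$ is irreducible on every open subgroup, $s$ is irreducible, and $r\otimes s$ is regular, then $r\otimes s$ is irreducible.*

*Proof.* Let $H$ be the identity component of the Zariski closure of the image of $r\oplus s$. It is reductive and, by Sen's theorem, contains the Hodge–Tate cocharacters. So the weights of $H$ on $r\otimes s$ have multiplicity one.

Suppose that a simple factor of $H$ acts nontrivially on both $r$ and $s$. For a root $\alpha$ of that factor, $r$ has weights $\lambda,\lambda-\alpha$ and $s$ has weights $\mu,\mu-\alpha$. Then $\lambda+\mu-\alpha$ occurs twice, which is impossible.

Hence some subgroup of $H$ acts irreducibly on $r$ and trivially on $s$. Every subrepresentation of $r\otimes s$ is therefore $r\otimes s'$ with $s'$ a subrepresentation of $s$. ∎

If $\pi$ has a twist of Steinberg as a local component, then $r_\iota(\pi)$ is irreducible on every open subgroup, since the restriction is semisimple and locally indecomposable. The same conclusion is well known for non-CM Hilbert modular forms. By [PT, Theorem 1.7], some $r_\iota(\sigma)$ is irreducible. So Corollary B follows from Theorem A and Lemma 2.1, its last assertion by induction.

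## 3. Connectedness of Hecke algebras

Let $F$ be a CM field containing an imaginary quadratic field, with $F/F^+$ unramified at all finite places and $[F^+:\mathbf Q]$ even. Fix $m\ge2$. Write $\mathbf A^\infty$ for the finite adeles of $F^+$, and $Z$ for the norm one torus of $F/F^+$.

Choose a nonempty finite set $W$ of split places of $F^+$ such that the groups $Z(F_w^+)$, $w\in W$, generate $Z(F^+)\backslash Z(\mathbf A^\infty)/Z(\widehat{\mathcal O}_{F^+})$. This group is a quotient of the class group of $F$, so $W$ can be chosen to avoid any given finite set.

Let $\Omega$ be the set of algebraic numbers of degree at most $m^2$ over $F$ which have absolute value 1 at all archimedean places, are units away from $W$, and have valuation in $[-2,2]$ above $W$ (normalized on $F$). It is finite by Northcott's theorem. Let $\Sigma_W$ consist of the places of $F$ above $W$, and those below a prime dividing some $x-1$ with $x\in\Omega\setminus\{1\}$. Let $L_0$ be a finite Galois extension of $\mathbf Q$ containing all extensions of $F$ of degree at most $m$ that are unramified outside $\Sigma_W$.

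**Theorem 3.1.** *Let $S_{\rm St}$ and $S_{\rm ty}$ be nonempty finite sets of split places of $F^+$, disjoint from each other and from $W$. Assume that $\#S_{\rm St}$ is even, and that some place of $S_{\rm St}$ lies over a prime that splits completely in $L_0$. For each $v\in S_{\rm ty}$ fix $\tilde v\mid v$ and $m$ distinct characters of $k(\tilde v)^\times$.*

*Let $\mathcal A$ be the set of weight 0 CSD representations of $\mathrm{GL}_m(\mathbf A_F)$ with a given central character which are Steinberg at $S_{\rm St}$, principal series with the given inertial characters at $S_{\rm ty}$, and unramified elsewhere.*

*Then any two members of $\mathcal A$ are joined by a chain in $\mathcal A$ in which consecutive members $\xi,\xi'$ satisfy $\bar r_\iota(\xi)\cong\bar r_\iota(\xi')$ for some $\ell$ and $\iota$.*

*Proof.* We may assume that $\mathcal A$ is nonempty.

**Step 1: the space of forms.** The parity assumptions give a division algebra $B$ of degree $m$ over $F$ and an associated unitary group $G/F^+$, as in [CHT, §3.3]. The algebra $B$ is a division algebra at the places above $S_{\rm St}$ and is split elsewhere. The group $G$ has centre $Z$, is compact at infinity, and is quasi-split at the finite places outside $S_{\rm St}$.

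Let $U=\prod U_v$ be the units of the maximal order at $S_{\rm St}$, an Iwahori subgroup at $S_{\rm ty}$, and hyperspecial elsewhere. The given characters define a character $\chi$ of $U$. The given central character descends to a finite order character $\omega$ of $Z(F^+)\backslash Z(\mathbf A^\infty)$. Consider the functions
$$f:G(F^+)\backslash G(\mathbf A^\infty)\to\mathbf C,\qquad f(gzu)=\omega(z)\chi(u)f(g).$$

We use base change and descent for $G$ (Clozel and Labesse; see [CHT, §3.3] and [HT, §VI.2]). These match the automorphic representations of $G$ that are trivial at infinity with conjugate self-dual discrete representations of $\mathrm{GL}_m(\mathbf A_F)$ of weight 0. Every cuspidal one that is square-integrable above $S_{\rm St}$ occurs. The matching is given by Jacquet–Langlands at split places, and respects unramified representations at inert places.

A representation containing $\chi|_{U_v}$, for $v\in S_{\rm ty}$, is a principal series with the given inertial characters. Since these are distinct, a discrete representation with such a component is cuspidal. So the systems of Hecke eigenvalues in our space correspond exactly to the members of $\mathcal A$. Here we use the standard operators $T_w^{(i)}$ at split places outside $S_{\rm St}\cup S_{\rm ty}$.

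**Step 2: small elements are central.** For $w\in W$ put $H_w=U_w\,\mathrm{diag}(\varpi_w,1,\dots,1)\,U_w$. Suppose that $\gamma\in G(F^+)$ and
$$g^{-1}\gamma g\in Z(\mathbf A^\infty)\,h_2Uh_1^{-1},$$
where either $h_1=h_2=1$ or $h_1,h_2\in H_w$. We claim that $\gamma$ is central.

The ratios of the eigenvalues of $\gamma\in B^\times$ lie in $\Omega$. At a place $v\notin\Sigma_W$ the eigenvalues are units multiplied by a single element of $F_v^\times$, and distinct units among these have distinct reductions. So inertia at $v$ fixes every eigenvalue. Thus the field $F(\gamma)$ embeds in $L_0$. Some place at which $B$ is a division algebra therefore splits completely in $F(\gamma)\subset B$. This forces $F(\gamma)=F$.

Let $X=G(F^+)\backslash G(\mathbf A^\infty)/Z(\mathbf A^\infty)U$, a finite set. The case $h_1=h_2=1$ shows that evaluation at representatives identifies our space with $\mathbf C^X$, with its standard inner product. The other case shows that the points $gh$, for $h\in H_w/U_w$, are distinct in $X$. So the $(x,y)$ entry of $T_w^{(1)}$ is a root of unity, in particular nonzero, whenever $y$ is one of these neighbours of $x$.

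The resulting graph on $X$, using all $w\in W$, is connected. Indeed, $U_w$ and $H_w$ generate $G(F_w^+)$. The reduced norm maps $G(F^+)$ onto $Z(F^+)$ and $U$ onto $Z(\widehat{\mathcal O}_{F^+})$. The choice of $W$ and strong approximation for $G^{\rm der}$ then give $G(\mathbf A^\infty)=G(F^+)\,g\,U\prod_{w\in W}G(F_w^+)$ for every $g$.

**Step 3: idempotents.** Let $E\subset\mathbf C$ be a CM number field containing the values of $\omega$ and $\chi$ and all Hecke eigenvalues. It exists because fields of rationality are CM or totally real [PT, §1]. Let $\mathbf T\subset M_X(\mathcal O_E)$ be the $\mathcal O_E$-algebra generated by the $T_w^{(i)}$. It is commutative and stable under adjoints, so its elements are normal operators.

An idempotent $e\in\mathbf T$ is therefore self-adjoint, and
$$e_{xx}=\sum_y e_{xy}\overline{e_{xy}} .$$
Complex conjugation commutes with all embeddings of $E$. So every conjugate of $e_{xx}$ is real and at least its own square, and hence lies in $[0,1]$. The algebraic integer $e_{xx}(1-e_{xx})$ has all its conjugates in $[0,1/4]$, so it is zero. The displayed identity now gives $e_{xy}=0$ for $y\neq x$.

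Thus $e$ is diagonal. It commutes with each $T_w^{(1)}$, so by Step 2 its diagonal is constant along the edges of a connected graph. Hence $e$ is $0$ or $1$, and $\operatorname{Spec}\mathbf T$ is connected.

**Step 4.** The irreducible components of $\operatorname{Spec}\mathbf T$ are copies of $\operatorname{Spec}\mathcal O_E$ indexed by $\mathcal A$. Two of them meet exactly when the eigenvalues are congruent modulo a prime of $E$. By Chebotarev and Brauer–Nesbitt, the residual representations at that prime are then isomorphic. ∎

## 4. A lifting theorem for every prime

For odd $\ell$, the theorem of this section is close to [ADP, Theorem 3.6]. For $\ell=2$, the theorem of [Th] requires potential crystallinity and, in even dimension, strong residual oddness. We can guarantee neither. We avoid the second condition by fixing determinants and framing at the real places, as Kisin and Khare–Wintenberger do for $\mathrm{GL}_2$.

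**Definition.** Let $K/\mathbf Q_p$ be finite. Representations $\rho_1,\rho_2:G_K\to\mathrm{GL}_N(\overline{\mathbf Q}_\ell)$ are *linked* if there are

* a finite extension $K'/K$, and the ring of integers $\mathcal O$ of a finite extension $E/\mathbf Q_\ell$;
* a complete Noetherian local $\mathcal O$-algebra $A$ that is a domain, and a continuous $\rho_A:G_{K'}\to\mathrm{GL}_N(A)$;
* $\mathcal O$-algebra maps $x_1,x_2:A\to\mathcal O$ with $x_i\circ\rho_A\cong\rho_i|_{G_{K'}}$ over $\overline{\mathbf Q}_\ell$.

If $p=\ell$, we require all $\overline{\mathbf Q}_\ell$-points of $\rho_A$ to be semistable with the same labelled weights.

We may enlarge $\mathcal O$, because the geometric components of $A$ are conjugate and so each contains $x_1$ and $x_2$. Being linked is preserved by duality, and by tensoring with a fixed representation (de Rham if $p=\ell$).

**Lemma 4.1.** *Let $\rho_1,\rho_2:G_K\to\mathrm{GL}_N(\mathcal O)$ be linked and pure, with the same determinant, and regular if $p=\ell$. After enlarging $\mathcal O$, the following holds over every finite $K'$ containing a certain finite extension of $K$.*

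*Both reductions are trivial. Let $R$ be the lifting ring with determinant $\det\rho_1$, semistable with the given weights if $p=\ell$. Then $\rho_1$ and $\rho_2$ are smooth points of $R[1/\ell]$ on a common component. Its relative dimension is $N^2-1$, increased by $[K':\mathbf Q_\ell]N(N-1)/2$ if $p=\ell$.*

*Proof.* Without the determinant condition, pure points are smooth of dimension one more than stated ([BLGGT, Lemma 1.3.2], [Al, Theorem D], [Ki1, Theorem 3.3.4]). In characteristic zero, an infinitesimal unramified character has a unique $N$-th root. So fixing the determinant removes one smooth variable.

Each pure point thus lies on a unique component, and lying on a common component is transitive among pure points.

Enlarge $K'$ so that $\rho_A$ is residually trivial and $\det\rho_A/\det\rho_1$ is unramified, with value $\beta$ on Frobenius. Over the unramified extension of degree $N$, twist $\rho_A$ by the unramified character with value $\beta^{-1}$. This makes the determinant constant. Since $x_i(\beta)=1$, it does not change the points $x_i$.

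It remains to change lattices. Write $\rho_i=g\rho_i'g^{-1}$, where $\rho_i'=x_i\circ\rho_A$ and, after enlarging $E$, $g\in\mathrm{SL}_N(E)$. Since $g$ is a product of elementary matrices, there is $g(x)\in\mathrm{SL}_N(E[x])$ with $g(0)=1$ and $g(\ell)=g$. On a small open subgroup, $g(x)\rho_i'g(x)^{-1}$ takes values in $1+\ell M_N(\mathcal O[x])$. This family over $\mathcal O[[x]]$ joins $\rho_i'$ to $\rho_i$. ∎

**Definition.** A representation $\bar\rho:G_F\to\mathrm{GL}_N(\overline{\mathbf F}_\ell)$, with $N\ge2$, is *ample* if the commutator subgroup $\Gamma$ of its image satisfies the following conditions.

1. $\Gamma$ is perfect and irreducible.
2. $H^1(\Gamma,\mathfrak{gl}_N/\text{scalars})=0$.
3. Some $\gamma\in\Gamma$ has $N$ distinct eigenvalues and fixes a nonzero vector in every irreducible $\Gamma$-subquotient of $\mathfrak{gl}_N$.

Ampleness is preserved by twists and by soluble base change.

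**Theorem 4.2.** *Let $F$ be imaginary CM and let $\ell$ be any prime. Let $\rho_1,\rho_2:G_F\to\mathrm{GL}_N(\overline{\mathbf Q}_\ell)$ be algebraic and totally odd polarized, with the same multiplier and the same determinant. Suppose that they are pure and linked at every finite place, and that $\bar\rho_1\cong\bar\rho_2$ is ample. If $\rho_1$ is automorphic, then so is $\rho_2$.*

*Proof.* Choose lattices with the same reduction, over a large coefficient ring $\mathcal O$ with residue field $k$. After a twist and a soluble base change, we may assume the following.

* $\rho_1$ comes from a CSD representation.
* $F/F^+$ is unramified at all finite places, and $4\mid[F^+:\mathbf Q]$.
* There is a finite set $S$ of split places of $F^+$ containing the places above $\ell$, all ramified places, and some $v_0\nmid\ell$. The conclusion of Lemma 4.1 holds over $F_{\tilde v}$ for each $v\in S$.

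Put $T=S\cup\{v\mid\infty\}$.

Extend $\rho_1$ to a homomorphism $G_{F^+}\to\mathcal G_N(\mathcal O)$, where $\mathcal G_N$ is the group of [CHT, §2.1]. Such extensions correspond to choices of the symmetric polarizing form. Let $\bar\rho$ be the reduction. We consider lifts of $\bar\rho$ whose projection to $\mathcal G_N/\mathrm{SL}_N$ equals that of $\rho_1$. After enlarging $\mathcal O$ and rescaling its form, $\rho_2$ is such a lift.

The relevant adjoint module is $\mathfrak g=\mathfrak{sl}_N(k)$. Its dual is $\mathfrak g^*=\mathfrak{gl}_N(k)/k$.

**Local rings.** For $v\in S$, let $R_v$ be the ring of Lemma 4.1. For real $v$, the lifting ring $R_v$ is a completed local ring of
$$Y=\{B={}^tB,\ \det B=u\},\qquad u\in\mathcal O^\times .$$
This is a flat hypersurface with smooth generic fibre, of relative dimension $N(N+1)/2-1$.

Its special fibre is geometrically integral. Indeed, $\det B-u$ is linear in $B_{11}$, with leading coefficient a homogeneous polynomial. The other coefficient has nonzero constant term, so the two are coprime. By Serre's criterion $Y$ is normal. Hence $R_v$ is a domain, and remains one after any extension of $\mathcal O$.

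Put $R_{\rm loc}=\widehat\bigotimes_{v\in T}R_v$. By [BLGHT, Lemma 3.3], $\rho_1$ and $\rho_2$ are smooth points of the generic fibre on a common component of $R_{\rm loc}$. Adding the local dimensions, this component has dimension $1+\#T\,(N^2-1)$.

**Taylor–Wiles places.** Let $b=\dim H^1(G_{F^+,S},\mathfrak g^*(1))$. For each $a\ge1$ we construct a set $Q$ of $b$ split places outside $S$ such that

* $q_v\equiv1\pmod{\ell^a}$ and $\bar\rho(\mathrm{Frob}_{\tilde v})$ is conjugate to $\gamma$, for each $v\in Q$;
* $H^1(G_{F^+,S},\mathfrak g^*(1))$ injects into $\bigoplus_{v\in Q}H^1(F_v^+,\mathfrak g^*(1))$.

Let $H$ be the preimage of $\Gamma$ in $G_{F(\zeta_{\ell^a})}$. It is normal in $G_F$ and maps onto $\Gamma$. Condition 1 gives $(\mathfrak g^*)^\Gamma=0$, so a nonzero class $\phi$ remains nonzero on $H$. By condition 2, it restricts to a nonzero homomorphism on $H_1=H\cap\ker\bar\rho$.

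The span of $\phi(H_1)$ is a $\Gamma$-submodule. By condition 3, and since $\gamma$ has order prime to $\ell$, it has nonzero image in $\mathfrak g^*/(\gamma-1)\mathfrak g^*$. So some $h\in H$ above $\gamma$ has $\phi(h)\notin(\gamma-1)\mathfrak g^*$. Chebotarev gives a place at which $\phi$ is nonzero, and repeating this gives $Q$.

**Global rings.** Let $R_Q^\square$ classify tuples $(\rho,(\alpha_v)_{v\in T})$, with no equivalence relation. Here $\rho$ is a lift as above, unramified outside $S\cup Q$ and satisfying the local conditions at $\ell$. Each $\alpha_v$ is a point of $\mathrm{SL}_N$ congruent to 1. The lifts $\alpha_v^{-1}\rho\,\alpha_v$ make $R_Q^\square$ an $R_{\rm loc}$-algebra.

The relative tangent space consists of cocycles in $\mathfrak g$ together with trivializations at the places of $T$. Its dimension is
$$\dim\ker\Big(H^1(G_{F^+,S\cup Q},\mathfrak g)\to\bigoplus_{v\in T}H^1(F_v^+,\mathfrak g)\Big)+\dim\mathfrak g-h^0(F^+,\mathfrak g)+\sum_{v\in T}h^0(F_v^+,\mathfrak g).$$
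Apply the Greenberg–Wiles formula, which is valid for $\ell=2$ with the real places included. The dual Selmer group vanishes by the choice of $Q$, and $H^0(F^+,\mathfrak g^*(1))=0$. Each $v\in Q$ contributes $\dim(\mathfrak g^*)^\gamma=N-1$. The remaining terms cancel, so the dimension is
$$g=N^2-1+b(N-1).$$
Thus $R_Q^\square$ is a quotient of $R_\infty=R_{\rm loc}[[X_1,\dots,X_g]]$.

Let $R_Q$ classify deformations of $\bar\rho|_{G_F}$ with determinant $\det\rho_1$, with the same local conditions, that admit a symmetric polarizing form with the given multiplier. The last condition is closed. Indeed, by Carayol's lemma the existence of a form is a condition on traces. The form is then unique up to a scalar, and symmetry is one further equation.

Put $j=(\#T+1)(N^2-1)$. To pass from $R_Q$ to $R_Q^\square$ we choose a lift in the deformation class and the $\alpha_v$, which adjoins $j$ variables. We then scale a fixed form by some $z\equiv1$, subject to an equation $z^N=u$ with $u\equiv 1$. So $R_Q^\square$ is finite free over $R_Q[[y_1,\dots,y_j]]$, of rank the $\ell$-part of $N$. Also $R_Q^\square\otimes_{R_Q}R_\emptyset=R_\emptyset^\square$.

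**Modules.** Let $G$ now be a definite unitary group in $N$ variables, quasi-split at all finite places. By [La, Théorème 5.4, Corollaire 5.3], $\rho_1$ arises from an algebraic automorphic form on $G$, and every eigenform on $G$ with irreducible Galois representation comes from a CSD representation.

Fix the weight and the central character of the form giving $\rho_1$. Choose a level $U$ at which it occurs, hyperspecial outside $S$ and Iwahori above $\ell$, such that $U_{v_0}$ has torsion-free image in $\mathrm{PGL}_N$. Then all the finite groups $(G(F^+)\cap gUZ(\mathbf A^\infty)g^{-1})/Z(F^+)$ are trivial. Let $M_\emptyset$ be the $\mathcal O$-module of these forms, localized at $\bar\rho$. By (F1) it is an $R_\emptyset$-module.

At $v\in Q$ the universal deformation is a sum of $N$ characters whose product is unramified. Order them. Their restrictions to inertia give a map $\Delta_v\to R_Q^\times$, where $\Delta_v$ is the maximal $\ell$-quotient of $(k(v)^\times)^N/k(v)^\times$. Put $\Delta_Q=\prod_{v\in Q}\Delta_v$.

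Define $M_Q$ using the kernel of $\mathrm{Iw}_v\to\Delta_v$ as level at each $v\in Q$, localizing also at the chosen ordering of the Frobenius eigenvalues. By local–global compatibility, the diamond action of $\Delta_Q$ agrees with the action through $R_Q$. Since the stabilizers are trivial, $M_Q$ is free over $\mathcal O[\Delta_Q]$, and its coinvariants are the corresponding module at Iwahori level.

That module is isomorphic to $M_\emptyset$, for every $\ell$. The ranks agree by local–global compatibility. Modulo the maximal ideal of $\mathcal O$, the Iwahori–Hecke algebra at $v$ is $k[\mathbf Z^N\rtimes S_N]$. Spherical vectors are $S_N$-invariant, and $S_N$ permutes the $N!$ localizations simply transitively. So projection from spherical vectors to one localization is injective over $k$, and hence is an isomorphism over $\mathcal O$.

**Patching.** Put $M_Q^\square=M_Q\otimes_{R_Q}R_Q^\square$. It is free over $\mathcal O[\Delta_Q][[y_1,\dots,y_j]]$, of rank independent of $Q$, with $\Delta_Q$-coinvariants $M_\emptyset^\square$. Let
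$$S_\infty=\mathcal O[[\mathbf Z_\ell^{\,b(N-1)}]][[y_1,\dots,y_j]],$$
and let $\mathfrak a$ be the augmentation ideal of the group $\mathbf Z_\ell^{\,b(N-1)}$.

Let $a\to\infty$. The usual diagonal argument [Ki2, §3.3] gives a map $S_\infty\to R_\infty$ and an $R_\infty$-module $M_\infty$ that is finite free over $S_\infty$. It also gives a surjection $R_\infty/\mathfrak a\to R_\emptyset^\square$ and a compatible isomorphism $M_\infty/\mathfrak a\cong M_\emptyset^\square$.

The points $x_1,x_2$ of $R_\infty$ defined by $\rho_1,\rho_2$ lie on a common component $C$, and $x_1$ lies on no other component. We have
$$\dim C=1+\#T\,(N^2-1)+g=\dim S_\infty .$$
The depth of $M_\infty$ is $\dim S_\infty$, so every component of its support has at least this dimension. The support contains $x_1$, hence $C$, hence $x_2$. Since $x_2$ kills $\mathfrak a$, it lies in the support of $M_\emptyset^\square$. So $\rho_2$ lies in the support of $M_\emptyset$ and is automorphic. ∎

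## 5. Local links

**Lemma 5.1.** *Let $K/\mathbf Q_p$ be finite and let $r_1,r_2:G_K\to\mathrm{GL}_m(\overline{\mathbf Q}_\ell)$. They are linked in each of the following cases.*

*(a) $p\ne\ell$, and both are potentially unramified or both are Steinberg.*

*(b) $p=\ell>m$, $K/\mathbf Q_\ell$ is unramified, and both are crystalline of weight 0, with lattices having isomorphic reductions.*

*(c) $p=\ell$, and both are Steinberg of weight 0.*

*In the next case, $\delta\circ r_1$ and $r_2$ are linked for some $\delta$ in the inertia subgroup of $\mathrm{Gal}(\overline{\mathbf Q}_\ell/\mathbf Q_\ell)$, acting on coefficients.*

*(d) $K=\mathbf Q_\ell$, and both are potentially crystalline of weight 0, with the same $P$-generic type and the same semisimplified reduction.*

*Proof.* (a) After extending $K$, use the universal unramified lift of the trivial representation in the first case. In the second, use the universal unramified twist of one Steinberg representation.

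(b) The Fontaine–Laffaille lifting ring is formally smooth [CHT, §2.4.1].

(c) Normalize Newton and Hodge numbers so that $\epsilon^{-1}$ has both equal to 1. The slopes of $D_{\rm st}(r_i)$ are consecutive and have the same sum as the weights, so they are $0,\dots,m-1$. The submodule $\ker N^j$ has Newton number $0+\dots+(j-1)$, and its Hodge number is at least this. So it is weakly admissible. Thus $r_i$ is an unramified twist of an upper triangular representation $r_i'$ with diagonal $(1,\epsilon^{-1},\dots,\epsilon^{1-m})$. This observation is due to Geraghty and is also used in [ADP].

We construct an upper triangular representation over $E[x]$ with this diagonal and with entries of bounded degree, equal to $r_1'$ at $x=0$ and to $r_2'$ at $x=\ell$. We proceed one superdiagonal at a time. On the first, interpolate the cocycles linearly. On the $j$-th, for $j\ge2$, the obstructions lie in $H^2(G_K,E(j))\otimes E[x]$, which is zero by local duality. Any solution differs from $r_1'$ and $r_2'$ at the two points by cocycles, and we correct it by cocycles linear in $x$.

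Conjugation by a constant diagonal matrix makes all entries lie in $\mathcal O[x]$. After extending $K$, twist by the universal unramified character. We obtain a family over $\mathcal O[[x,y]]$ through $r_1$ and $r_2$. All its points are ordinary of weight 0, and hence semistable [Ne, §1].

(d) Over $\overline{\mathbf Z}_\ell$, choose lattices with the same semisimple reduction. By (F6), the lifting ring is a domain over $W(k)$ for every large finite $k$. So inertia permutes its finitely many geometric components transitively. Choose $\delta$ carrying a component through $r_1$ to a component through $r_2$. ∎

Conjugation of coefficients by inertia is used for a different purpose in [NT].

## 6. A criterion for ampleness

Call a semisimple matrix with eigenvalues $x_1,\dots,x_d$ *$D$-generic* if $\prod x_i^{c_i}\ne1$ for every nonzero $c\in\mathbf Z^d$ with all $|c_i|\le D$. Call a representation *primitive* if it is irreducible and is not induced from a proper subgroup.

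**Lemma 6.1.** *Given $m,n\ge3$, there is $D\ge\max(m,n)$, independent of $\ell$ and $F$, with the following property. Let $\bar r,\bar s$ be primitive representations of $G_F$ over $\overline{\mathbf F}_\ell$, of dimensions $m$ and $n$. If $\bar r(G_F)$ and $\bar s(\ker\bar r)$ contain $D$-generic elements, then $\bar r\otimes\bar s$ is ample.*

*Proof.* Let $\Gamma\subset\mathrm{GL}_d$ be either image. Let $g\in\Gamma$ be $D$-generic, and let $T$ be the maximal torus containing $g$.

The $\Gamma$-conjugates of $T$ generate a closed connected group $H$ normalized by $\Gamma$. The standard representation of $H$ is semisimple and multiplicity free, and $\Gamma$ permutes its summands. By primitivity it is irreducible. A connected irreducible subgroup of $\mathrm{GL}_d$ containing $T$ is all of $\mathrm{GL}_d$.

For large $D$, the element $g$ separates the weights of $V_d$. Every $\Gamma$-stable subspace of $V_d\otimes\overline{\mathbf F}_\ell$ is then $T$-stable, and hence $H$-stable. By (F7), $[\Gamma,\Gamma]$ is conjugate to $\mathrm{SL}_d(a)$ or $\mathrm{SU}_d(a)$. The projective order of $g$ exceeds $D$, so we can make $a$ as large as we wish.

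Call the two commutator subgroups $G_1$ and $G_2$. The group $\bar s(\ker\bar r)$ is normal and not scalar, so it contains $G_2$. Hence the commutator subgroup of the image of $\bar r\oplus\bar s$ is $G_1\times G_2$. This gives condition 1.

For large $a$, each $G_i$ is perfect with trivial Schur multiplier, so $H^1$ and $H^2$ with coefficients in $\overline{\mathbf F}_\ell$ vanish. By Künneth and inflation, condition 2 follows once we show that $H^1(G,\mathfrak{gl}_d)=0$ for $G=G_1,G_2$.

Take a lift of the inclusion of $G$ to the dual numbers. In the unitary case use an orthonormal basis. The diagonal subgroup of $G$ has order prime to $\ell$, so we may assume that the lift is constant on it. The group $G$ is generated by the subgroups $G^{(i)}\cong\mathrm{SL}_2(a)$ acting on coordinates $i,i+1$ (see [BS] for the unitary case).

The subgroup $G^{(i)}$ commutes with the diagonal elements whose entries $i$ and $i+1$ agree. So its lift is block diagonal, and is trivial on the $1\times1$ blocks because $G^{(i)}$ is perfect. Since $H^1(\mathrm{SL}_2(a),\mathfrak{gl}_2)=0$ [GHT, Corollary 9.4], the cocycle on the $2\times2$ block is the coboundary of a matrix $X_i$. This matrix commutes with the diagonal subgroup of $G^{(i)}$, so it is diagonal. Choose one diagonal matrix whose successive differences agree with those of the $X_i$. It trivializes the cocycle on every $G^{(i)}$, and hence on $G$.

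Finally, for large $a$ we can choose diagonal $\gamma_i\in G_i$ such that $\gamma=\gamma_1\otimes\gamma_2$ has distinct eigenvalues. The composition factors of $\mathfrak{gl}_d$ are trivial or equal to $\mathfrak{sl}_d/(\mathfrak{sl}_d\cap\text{scalars})$. As $d\ge3$, the latter contains nonzero diagonal classes. The composition factors of $\mathfrak{gl}_{mn}$ are tensor products of these, so each has a nonzero $\gamma$-fixed vector. This is condition 3. ∎

## 7. Local conditions that force primitivity at every prime

Using auxiliary ramification to force large image goes back to the good dihedral primes of Khare–Wintenberger; compare [ADP] and [NT]. Those constructions use supercuspidal types. We need types all of whose Galois conjugates are $P$-generic, so we use principal series types together with Steinberg places.

Let $d\in\{m,n\}$. Let $P$ be the polynomial of (F6) in rank $d$, with top homogeneous part $P_{\rm top}$. Fix integers $a_1,\dots,a_d$ such that the following numbers are all nonzero:

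* the sums $\sum c_ia_i$, for $c\neq0$ with all $|c_i|\le D$;
* the values of $P_{\rm top}$ at all permutations of $(a_1,\dots,a_d)$.

Below, $t>d$ is always a prime dividing none of these numbers.

A *type place of order $t$* is a place $\mathfrak q$ of $F$ of degree one, over a prime $q\equiv1\pmod t$ unramified in $F$, together with a complex character $\chi$ of $\mathbf F_q^\times$ of order $t$. At such a place we impose the inertial type $\bigoplus\chi^{a_i}$. If $\ell\nmid qt$, a generator of tame inertia at $\mathfrak q$ is then $D$-generic modulo $\ell$.

**Lemma 7.1.** *If $q$ is large in terms of $t$, this type is $P$-generic for every $\iota:\overline{\mathbf Q}_q\cong\mathbf C$.*

*Proof.* The exponents are $\mu_i=(q-1)y_i/t$, where $t>y_1>\dots>y_d\ge0$ and $y$ is congruent modulo $t$ to a unit multiple of a permutation of $a$. The inequalities in (F6) hold for large $q$. We have $\mu\equiv-y/t\pmod q$. The integer $t^{\deg P}P(-y/t)$ is congruent to $P_{\rm top}(-y)$ modulo $t$, so it is nonzero. There are finitely many possible $y$, and a large $q$ divides none of these integers. ∎

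**Proposition 7.2.** *Let $\mathcal P$ and $\mathcal Q$ be finite sets of CSD representations, each of which has a Steinberg place. Assume that the tensor product of any member of $\mathcal P$ with any member of $\mathcal Q$ is regular. Assume that the members of $\mathcal P$ have rank $d$ and weights in $[-h,h]$, have Iwahori-fixed vectors everywhere, and are unramified outside a finite set $S_0$ of split places. Let $L_0$ be a number field.*

*By two replacements, we can impose on all members of $\mathcal P$ two new Steinberg places $v_1,v_2$ and finitely many type places, of two orders $t_1,t_2$. The weights and the other local conditions are unchanged, and so is each assertion $\mathsf T(\xi,\xi')$ with $\xi\in\mathcal P$ and $\xi'\in\mathcal Q$. Moreover:*

1. *The new places lie over distinct primes, which avoid any given finite set. The prime below $v_1$ splits completely in $L_0$. All the types satisfy the conclusion of Lemma 7.1, and no type place lies over $t_1$ or $t_2$.*
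2. *For every $\ell$ there is a type place with $\ell\nmid qt$.*
3. *Let $\xi$ be any CSD representation of rank $d$ with weights in $[-h,h]$ that satisfies the new conditions, has Iwahori-fixed vectors at $S_0$, and is unramified elsewhere. Then $\bar r_\iota(\xi)$ is primitive for every $\ell$ and every $\iota$.*

*Proof.* **One round of the construction.** The input is a finite set $\mathcal E$ of primes. It contains the primes to be avoided, all primes at most $\max(d,2dh+1)$, and all primes above which $F$ or a member of $\mathcal P\cup\mathcal Q$ ramifies.

By Lemma 2.1 and (F2), we can choose $t\notin\mathcal E$ that splits completely in $F$ and is suitable for all pairs. Fix $\iota:\overline{\mathbf Q}_t\cong\mathbf C$. Let $L_1/\mathbf Q$ be a finite Galois extension containing $L_0$, $F(\zeta_t)$, and the fields cut out by $\bar r_\iota(\xi)$ for $\xi\in\mathcal P$. In the second round, let it also contain $\alpha_1^{1/t}$, where $\alpha_1$ is the element produced in the first round.

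All places chosen below lie over distinct primes outside $\mathcal E$ that are unramified in $L_1$. The primes $q$ below type places are taken large enough that $q-1>2dht$ and Lemma 7.1 applies.

(i) Choose $\mathfrak q_0$ over a prime that splits completely in $L_1$.

(ii) Choose a principal prime $v=(\alpha)$, over a prime that splits completely in $L_1$, such that $\alpha$ is a primitive root modulo $\mathfrak q_0$ and
$$\alpha\equiv1\pmod{\mathfrak q_0^c\textstyle\prod_{p\in\mathcal E}p}.$$
The required ray class corresponds to an element of the inertia group at $\mathfrak q_0$, and $L_1$ is unramified there. So Chebotarev provides $v$.

(iii) Consider the finitely many extensions $K/F$ with $1<[K:F]\le d$ that are unramified outside $\mathcal E$, $v$ and $v^c$. For each of them, choose $\gamma\in G_{F(\zeta_t)}$ acting nontrivially on $\mathrm{Hom}_F(K,\overline F)$. This is possible because $K$ is unramified above $t$, while $F(\zeta_t)/F$ is totally ramified there.

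Replace $\gamma$ by a $t$-power of itself that has order prime to $t$ in the Galois closure over $\mathbf Q$ of $KL_1(\alpha^{1/t})$. Since $t>d$, it still acts nontrivially on $\mathrm{Hom}_F(K,\overline F)$. Choose a degree one place $\mathfrak q_K$ with Frobenius $\gamma$. Then:

* $\mathfrak q_K$ does not split completely in $K$, and its norm is $1$ modulo $t$;
* each $\bar r_\iota(\xi)(\mathrm{Frob}_{\mathfrak q_K})$ is semisimple;
* $\alpha$ is a $t$-th power modulo $\mathfrak q_K$ and modulo $\mathfrak q_K^c$.

In the second round, $\alpha_1$ is also a $t$-th power modulo $\mathfrak q_0$, all the $\mathfrak q_K$, and their conjugates.

At $\mathfrak q_0$ and the $\mathfrak q_K$, the residual representations are sums of unramified characters. They therefore have lifts of type $\bigoplus\chi^{a_i}$. At $v$ they have Steinberg lifts. Make the replacement with these lifts, keeping the old local lifts above $t$ and at the old ramified places.

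**The two rounds.** Perform one round, with input $\mathcal E_1$, obtaining $t_1$ and $v_1=(\alpha_1)$. Put $C=2d^2h+d^3$. For $e\ge1$, consider the numbers
$$\zeta-\prod_{\tau:F\to\overline{\mathbf Q}}\tau(\alpha_1)^{k_\tau},\qquad \zeta\text{ of order }t_1,\quad|k_\tau|\le Ce .$$
They are nonzero, because the $\tau(\alpha_1)$ are pairwise coprime non-units. Let $\mathcal B(e)$ be the finite set of primes above which one of these numbers is not a unit.

Let $\mathcal E_2$ contain $\mathcal E_1$, $t_1$, $\mathcal B(1)$, and the primes below the places of the first round. Perform a second round with input $\mathcal E_2$, obtaining $t_2$ and $v_2=(\alpha_2)$. Choose its type places over primes outside $\mathcal B(t_2)$.

Assertions 1 and 2 now hold. To prove 3, fix $\ell$ and $\iota$ and put $\bar r=\bar r_\iota(\xi)$.

If $\ell\notin\mathcal E_2$, put $e=t_2$ when $\ell$ lies below a type place, and $e=1$ otherwise. In this case $\ell$ is unramified in $F$ and $\ell-1>2dhe$. At a type place above $\ell$, where $F_w=\mathbf Q_\ell$, the representation becomes crystalline over a tame extension of degree $e$. At the other places above $\ell$ it is semistable.

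For $y\in\mathbf Z_{(\ell)}/\mathbf Z$, let $\theta_y$ be the tame inertial character $g\mapsto g(\ell^y)/\ell^y$. By (F5), when $\ell\notin\mathcal E_2$, every character of inertia in $\bar r$ at a place $w\mid\ell$ is of the form $\theta_y$ with
$$y\in\Big[-\frac h{\ell-1},\frac h{\ell-1}\Big]+\frac1e\mathbf Z. \tag{1}$$

**Irreducibility.** Suppose that $\bar r$ has a constituent $\bar r_1$ of dimension $j$ with $0<j<d$. Put
$$\psi=(\det\bar r_1)^d(\det\bar r)^{-j},$$
and view it as an idele class character. It has the following properties.

* It is tame everywhere, and unramified away from $\ell$ and the type places.
* At a type place with $\ell\nmid qt$, its restriction to the units is $\chi^{\sum c_ia_i}$ with each $c_i\in\{d-j,-j\}$. This has order $t$. If $\ell=t$, it is unramified there.
* At $v_i\nmid\ell$, the semisimplification of $\bar r$ is a twist of $\bigoplus_{k<d}\bar\epsilon^{-k}$. So $\psi_{v_i}(\alpha_i)=N_{F/\mathbf Q}(\alpha_i)^k$ for some $|k|\le d^3$.

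Suppose first that $\ell\in\mathcal E_2$. We use $\prod_w\psi_w(\alpha_2)=1$. The factors above $\mathcal E_2$ are trivial, by the congruence on $\alpha_2$. The factor at $v_2$ is trivial, since $N(\alpha_2)\equiv1\pmod\ell$. The factors at the second round's $\mathfrak q_0^c$, $\mathfrak q_K$ and $\mathfrak q_K^c$ are trivial by (ii) and (iii). The only remaining factor, at $\mathfrak q_0$, has order $t_2$. This is a contradiction.

Suppose next that $\ell\notin\mathcal E_2$. We use $\prod_w\psi_w(\alpha_1)^e=1$. The first round's $\mathfrak q_0$ contributes a root of unity of order $t_1$. All other type places not above $\ell$ contribute 1.

At $w\mid\ell$, the character $\psi_w^e$ is given on units by $\prod_\tau\bar\tau^{k_\tau}$ with $|k_\tau|\le2d^2he$. At a type place this follows from (1). At the other places it follows from (F5), by taking determinants of the local constituents.

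Including the factor at $v_1$, we obtain $\zeta\equiv\prod\tau(\alpha_1)^{k_\tau}$ modulo a prime above $\ell$, with $\zeta$ of order $t_1$ and $|k_\tau|\le Ce$. So $\ell\in\mathcal B(e)$, contrary to our choices.

**Primitivity.** Suppose that $\bar r$ is induced from $G_K$ with $1<[K:F]\le d$. Then $G_F$ permutes the corresponding blocks as it permutes $\mathrm{Hom}_F(K,\overline F)$. At a type place not above $\ell$, inertia acts through a $t$-group with $t>d$, so $K$ is unramified there.

If $\ell\in\mathcal E_2$, it follows that $K$ is one of the fields in step (iii) of the second round.

If $\ell\notin\mathcal E_2$, we claim that $K/F$ is unramified everywhere, so that $K$ is one of the fields of the first round. At the remaining places not above $\ell$, inertia acts through an $\ell$-group, and $\ell>d$. At $w\mid\ell$, wild inertia acts trivially on the set of blocks. Suppose that inertia has an orbit of size $e'>1$. The sum of the blocks in that orbit is invariant under twisting by $\theta_{1/e'}$. So two of the characters in (1) have ratio $\theta_{1/e'}$. But the distance from $1/e'$ to $\frac1e\mathbf Z$ is at least $1/(ed)$, which exceeds $2h/(\ell-1)$. This proves the claim.

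In either case we have a place $\mathfrak q_K$ with $\ell\nmid qt$. There $\bar r$ is a sum of characters that are distinct on inertia. Each block is stable under inertia, so it is a sum of the corresponding lines, and is stable under the whole decomposition group. Thus $\mathfrak q_K$ splits completely in $K$, a contradiction. ∎

## 8. Proof of Theorem A

We first construct a field that lets us raise the level at all primes that ramify in it.

**Lemma 8.1.** *Let $\Sigma_0$ be a finite set of primes and let $A\ge1$. There is a totally real abelian field $L$, unramified at any prescribed finite set of primes, in which every prime that lies in $\Sigma_0$ or ramifies in $L$ has residue degree divisible by $A$.*

*Proof.* Choose a large prime $p_0\equiv1\pmod{2A}$, and put $k=(2A)^3$. Let $p\in\Sigma_0\cup\{p_0\}$. For a prime $s\mid2A$, the number $p^{1/s^2}$ lies in no abelian extension of $\mathbf Q$. So, as $s$ varies, these numbers generate nontrivial extensions of $\mathbf Q(\zeta_{kp_0})$ of coprime degrees.

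By Chebotarev there is a large prime $p'\equiv1\pmod k$ that is a primitive root modulo $p_0$, and such that $p$ is not an $s^2$-th power modulo $p'$ for any prime $s\mid2A$. The order of $p$ modulo $p'$ is then divisible by $2A$.

Let $L$ be the compositum of $\mathbf Q(\zeta_{p_0})^+$ and all the $\mathbf Q(\zeta_{p'})^+$. Each $p$ has residue degree divisible by $A$ in $\mathbf Q(\zeta_{p'})^+$. Each $p'$ has residue degree divisible by $A$ in $\mathbf Q(\zeta_{p_0})^+$. ∎

We now prove the theorem. We may assume that $m,n\ge2$. We keep the names $F,\pi,\sigma$ after each base change or replacement.

**Step 1: first reductions.** An irreducible representation becomes reducible over only finitely many quadratic extensions. So by (F1) we may assume that $F$ contains an imaginary quadratic field.

If $m=2$, we use Harris's tensor trick, as in [ADP]. Choose a quadratic CM extension $M/F$ over which the tensor product stays irreducible. Choose an algebraic character $\theta$ of $G_M$ with $\theta\theta^c=1$, whose two weights above each embedding of $F$ are far apart [BLGGT, §A.2]. Replace $r_\iota(\pi)$ by $r_\iota(\pi)\otimes\mathrm{Ind}\,\theta$, which is automorphic. The new tensor product is regular, and hence irreducible by Mackey's criterion. By (F1), its automorphy implies that of the old one. Do the same if $n=2$.

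So we may assume that $m,n\ge3$ and, after twisting, that $\pi$ and $\sigma$ are CSD.

By [PT, Theorem 2.1], a pure, regular, totally odd polarized compatible system is a direct sum of compatible systems that become cuspidal automorphic over a CM extension. Our tensor product has an irreducible member, so there is only one summand. By [PT, Theorem 1.7], it is irreducible above a set of primes of positive density. By (F2), there is a suitable prime $\ell_0$.

**Step 2: weights.** Make a replacement at $\ell_0$. Choose the base change so that the places above $\ell_0$ and all ramified places are split, and so that $\bar\epsilon$ and both residual representations are trivial locally above $\ell_0$. At those places prescribe sums of powers of $\epsilon$. At one further split place, where $\bar\epsilon$ and both residual representations are trivial, prescribe Steinberg lifts.

In this way we arrange that $\pi$ and $\sigma$ both have a Steinberg place, that $\pi$ has weight 0, and that $\sigma$ has weights
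$$\{ai-(a-1)(n-1)/2:\ 0\le i<n\}$$
at every embedding, for some odd $a>m$. The tensor product of $\sigma$ with any weight 0 representation of rank $m$ is now regular.

**Step 3: an induced representation.** Let $M^+/F^+$ be totally real and cyclic of degree $m$, and put $M=FM^+$. Choose a conjugate self-dual Hecke character $\theta$ of $M$ whose automorphic induction $\pi_0$ has weight 0 [BLGGT, §A.2]. By regularity, $\pi_0$ is cuspidal and every $r_\iota(\pi_0)$ is irreducible.

We can arrange that $\pi_0$ and $\pi$ have the same central character. Both central characters are conjugate self-dual and trivial at infinity, so they are trivial on $\mathbf A_{F^+}^\times$. Their ratio is therefore a character of $Z(F^+)\backslash Z(\mathbf A^\infty)$, via $x\mapsto x/x^c$. This compact group embeds in its analogue for $M/M^+$. Extend the ratio to that group, and twist $\theta$ by the extension.

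The representation $r_\iota(\pi_0)\otimes r_\iota(\sigma)$ is irreducible by Lemma 2.1. It is induced from a twist of $r_\iota(\sigma)|_{G_M}$. So $\mathsf T(\pi_0,\sigma)$ holds by (F1).

**Step 4: Steinberg components at all small and ramified primes.** Make a soluble base change, linearly disjoint from $M$, after which $F/F^+$ is unramified at all finite places and $\pi,\pi_0,\sigma$ have Iwahori-fixed vectors everywhere. Let $\Sigma_0$ consist of the primes at most $m$, and the primes above which $F$, $\pi$, $\pi_0$ or $\sigma$ ramifies.

Choose $\ell_1\notin\Sigma_0$ that splits completely in $F$ and is suitable for both $(\pi,\sigma)$ and $(\pi_0,\sigma)$. Fix $\iota$ above $\ell_1$. Let $L'$ be the Galois closure over $\mathbf Q$ of the extension of $F(\zeta_{\ell_1})$ cut out by the three residual representations. Apply Lemma 8.1 with $A=2[L':\mathbf Q]$, requiring $L$ to be unramified at $\Sigma_0$ and at the primes that ramify in $L'$. Then $L$ and $L'$ are linearly disjoint.

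Replace $F$ by $FL$. Let $\Sigma$ be the union of $\Sigma_0$ and the primes ramified in $L$. By the choice of $A$, the degree $[F^+:\mathbf Q]$ is even, and every place $w$ above $\Sigma$ is split with $q_w\equiv1\pmod{\ell_1}$. At such a place the residual representations are unipotent on inertia and kill a Frobenius lift. So they have Steinberg lifts.

Replace $\pi$ and $\pi_0$ by weight 0 lifts that are Steinberg above $\Sigma$ and unramified elsewhere. If necessary, add one more common Steinberg place, so that the number of Steinberg places of $F^+$ is even.

After this and each later replacement, we restore the equality of central characters as follows. The ratio of the two determinants is everywhere unramified and residually trivial. So its order is a power of the prime used, which does not divide $m$. Twisting $\pi_0$ by a suitable power of this ratio makes the determinants equal, and changes no local condition.

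The field $F$ is now fixed. Choose $W$ and $L_0$ as in §3, with $W$ away from all ramified places of $\pi$, $\pi_0$ and $\sigma$.

**Step 5: large images.** Apply Proposition 7.2 with $\mathcal P=\{\sigma\}$ and $\mathcal Q=\{\pi,\pi_0\}$, avoiding the primes above which $\pi$ ramifies. From now on $\sigma$ is fixed.

Apply it again with $\mathcal P=\{\pi,\pi_0\}$ and $\mathcal Q=\{\sigma\}$. This time avoid the primes below $W$, those above which $\sigma$ ramifies, those ramified in the field of coefficients of $\sigma$, and those dividing the class number $h_F$.

Now $\pi$ and $\pi_0$ lie in one set $\mathcal A$ as in Theorem 3.1. The assertion $\mathsf T(\pi_0,\sigma)$ holds, and $\mathsf T(\pi,\sigma)$ implies the theorem.

For every $\xi\in\mathcal A$ and every $\ell$ and $\iota$, both $\bar r_\iota(\xi)$ and $\bar r_\iota(\sigma)$ are primitive. Each has a type place with $\ell\nmid qt$, and $\xi$ is unramified at the type places of $\sigma$. By Lemma 6.1, $\bar r_\iota(\xi)\otimes\bar r_\iota(\sigma)$ is ample.

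**Step 6: crossing a congruence.** By Theorem 3.1, it suffices to prove the following. If $\xi_1,\xi_2\in\mathcal A$ are congruent for some $\ell$ and $\iota$, and $\mathsf T(\xi_1,\sigma)$ holds, then $\mathsf T(\xi_2,\sigma)$ holds.

Put $r_i=r_\iota(\xi_i)$ and $s=r_\iota(\sigma)$. If no type place of $\mathcal A$ lies above $\ell$, put $\delta=1$. Otherwise there is exactly one conjugate pair of such places, and we choose $\delta$ by Lemma 5.1(d) applied there.

In the second case $\delta\circ s\cong s$, because $\ell$ is unramified in the field of coefficients of $\sigma$. Also $\delta$ fixes $\det r_1$. Indeed, this determinant is a power of $\epsilon$ times a character of order dividing $t_1t_2h_F$, which is prime to $\ell$.

In both cases, put $\rho_1=(\delta\circ r_1)\otimes s$ and $\rho_2=r_2\otimes s$. Then $\rho_1\cong\delta\circ(r_1\otimes s)$ is automorphic by (F1). The representations $\rho_1$ and $\rho_2$ are pure and totally odd polarized. They have the same multiplier, the same determinant and the same ample reduction.

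It remains to check that $\delta\circ r_1$ and $r_2$ are linked at every finite place $w$.

* If $w\nmid\ell$, this is Lemma 5.1(a).
* If $w\mid\ell$ is a Steinberg place, it is Lemma 5.1(c).
* If $w\mid\ell$ is a type place, it holds by the choice of $\delta$, and at the conjugate place by duality.
* For any other $w\mid\ell$ we have $\ell\notin\Sigma$. So $\ell>m$, the prime $\ell$ is unramified in $F$, and both representations are crystalline at $w$. Lemma 5.1(b) applies to the global lattices.

Hence $\rho_1$ and $\rho_2$ are linked everywhere, and Theorem 4.2 shows that $\rho_2$ is automorphic.

This proves $\mathsf T(\pi,\sigma)$. The statement about local components follows from local–global compatibility. ∎
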